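# The price of feedback: minimax theory for ANOVA of Itô processes and for integrated volatility functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** A continuous Itô process with spot covariance $c_t$ is observed at $n$ equidistant times. We determine how well $\int_0^1 g(c_t)\,dt$ can be estimated when $c$ may depend arbitrarily on past returns. If $c$ is $H$-Hölder in mean, with $H\le 1/2$, the minimax rate is $n^{-2H/(2H+1)}$ for every smooth non-affine $g$. For $H<1/2$, root-$n$ estimation fails even for one fixed process whose law is known. For the residual variation in the Mykland–Zhang ANOVA with an Itô regression coefficient, we find the exact asymptotic minimax risk. It is the classical efficiency bound multiplied by an explicit factor greater than one, and rolling least squares attains it.

## 1. Introduction

Consider the $d$-dimensional process
$$dX_t=\mu_t\,dt+c_t^{1/2}\,dW_t,\qquad X_0=0,\quad 0\le t\le1, \tag{1}$$
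observed at the times $t_i=i/n$. Many targets of high-frequency statistics have the form
$$V(g)=\int_0^1g(c_t)\,dt .$$
Examples are quarticity and integrated betas, correlations and eigenvalues.

Mykland and Zhang [1] studied the regression $d\Xi=\rho\,dS+dZ$. Its residual sum of squares $\langle Z\rangle_1=\int_0^1v_t\,dt$ corresponds to $g(c)=c_{22}-c_{12}^2/c_{11}$. The error of their estimators is a bias of order $n^{-1/2}$ plus a mixed normal term of variance $2n^{-1}\int v_t^2dt$. They asked whether this variance is a lower bound in the nonparametric setting [1, §3.3].

### Previous results

**Estimators.** Following the block method of [2], Jacod and Rosenbaum [3] obtained an unbiased root-$n$ central limit theorem for smooth $g$. It holds for each fixed model in which $c$ is an Itô semimartingale. Other bias corrections are given in [4, 5]. Li and Liu [6] allowed an additional long-memory component, such as fractional Brownian motion with $H>1/2$.

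**Efficiency.** Clément, Delattre and Gloter [7], Renault, Sarisoy and Werker [8], and Li and Liu [6] proved that regular estimators cannot beat the variance in that central limit theorem. These results do not determine the worst-case risk over general adapted volatilities. Jacod and Rosenbaum wrote that a general theory of optimality "seems still out of reach" [3, §3.3].

**Minimax rates.** Minimax results are available for integrated volatility and volatility of volatility in the presence of jumps [9, 10], and for the roughness index itself [11]. We know of none for nonlinear $V(g)$ with general adapted volatility in the empirically important rough case $H<1/2$ [12].

There is a natural guess for that case. Suppose $d=1$, $\mu=0$, and $c$ is bounded, $H$-Hölder in $L^2$ and independent of $W$. Conditioning on $c$ shows that $\frac n3\sum_i(X_{t_i}-X_{t_{i-1}})^4$ estimates $\int c_t^2dt$ with error $O(n^{-1/2}+n^{-2H})$. This suggests that the root-$n$ rate survives down to $H=1/4$, as it does for variance estimation in nonparametric regression [13].

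We show that the threshold is $H=1/2$ once volatility may react to returns. At that threshold the efficiency bound is not the minimax risk.

## 2. Results

An estimator is a measurable function of $(X_{t_i})_{i\le n}$. We write $\|\cdot\|_q$ for the $L^q(\mathbb P)$ norm, $\Delta=1/n$, $I_i=[t_{i-1},t_i]$ and $\Delta_iX=X_{t_i}-X_{t_{i-1}}$.

### 2.1 The minimax rate

Let $\mathcal K$ be a compact convex set of positive definite matrices, with nonempty interior among the symmetric matrices. Fix $p\in[2,\infty)$. Let $\mathcal H(H,L)$ be the class of models (1), on any filtered space, in which $|\mu|\le1$ and $c$ is continuous, adapted and $\mathcal K$-valued, with
$$\|c_t-c_s\|_p\le L|t-s|^H .$$
Let $g$ be $C^2$ near $\mathcal K$ and not affine on $\mathcal K$.

**Theorem 1.** For $0<H\le1/2$ and $0<L\le n^H$,
$$\inf_{T}\ \sup_{\mathcal H(H,L)}\mathbb E|T-V(g)|\ \asymp\ n^{-1/2}+(Ln^{-H})^{2/(2H+1)} .$$
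The implied constants do not depend on $n$ or $L$.

For affine $g$, realized covariance attains the rate $n^{-1/2}$. So under rough volatility, the affine functionals are the only smooth ones that can be estimated at that rate.

The obstruction is also present when the model is held fixed.

**Theorem 2.** Let $H<1/2$ and $L>0$, and let $\varepsilon_n>0$ tend to zero. There is a single model in $\mathcal H(H,L)$ under which every sequence of estimators satisfies
$$\limsup_{n\to\infty}\ \mathbb P\big(|T_n-V(g)|>\varepsilon_n\,n^{-2H/(2H+1)}\big)\ge\tfrac12 .$$

Hence no bias correction can extend the central limit theorems of [3–6] to general rough volatility.

### 2.2 The exact constant for ANOVA

Let $W^1,W^2$ be independent Brownian motions in a common filtration, and let
$$dS=\sqrt{a}\,dW^1,\qquad dZ=\sqrt v\,dW^2,\qquad d\Xi=\rho\,dS+dZ .$$
We observe $X=(S,\Xi)$. Fix $\bar a,\bar v,\gamma>0$ and $\alpha\in(0,1/2]$. The class $\mathcal A(\Lambda)$ consists of the models with continuous adapted $a,v,\rho$ such that:

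* $1/\Lambda\le a\le\bar a$, $\ 0\le v\le\bar v$, and $\|a_t-a_s\|_2+\|v_t-v_s\|_2\le\Lambda|t-s|^\alpha$;
* $d\rho=b\,dt+dM$, where $M$ is a continuous martingale, $d\langle M\rangle=\eta^2dt$, and $\|b_t\|_8+\|\eta_t\|_8\le\Lambda$;
* $\mathbb E\langle\rho\rangle_1\le\gamma^2$.

The classical variance $2\int v_t^2dt$ is at most $2\bar v^2$ on this class. Define $f_*>1$ by
$$f_*-1-\log f_*=\frac{\gamma^2\bar a}{2\bar v}. \tag{2}$$
With $k=\lfloor\sqrt n/\log n\rfloor$, define the rolling least squares estimator
$$\widehat T_n=\frac1{k-1}\sum_{j=0}^{n-k}\mathrm{RSS}_j,\qquad \mathrm{RSS}_j=\min_\beta\sum_{i=j+1}^{j+k}(\Delta_i\Xi-\beta\Delta_iS)^2 .$$
It is a version of the estimators in [2, 3].

**Theorem 3.**

(a) For every $\Lambda$, uniformly over $\mathcal A(\Lambda)$,
$$\widehat T_n-\langle Z\rangle_1=\Big(\sum_i(\Delta_iZ)^2-\langle Z\rangle_1\Big)-\sum_i\Delta_i\rho\,\Delta_iS\,\Delta_iZ+o_{L^2}(n^{-1/2}). \tag{3}$$
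Moreover, $\limsup_n\sup_{\mathcal A(\Lambda)}n\,\mathbb E(\widehat T_n-\langle Z\rangle_1)^2\le2f_*\bar v^2$.

(b) No estimator does better:
$$\lim_{\Lambda\to\infty}\ \liminf_{n\to\infty}\ \inf_T\ \sup_{\mathcal A(\Lambda)}n\,\mathbb E(T-\langle Z\rangle_1)^2=2f_*\bar v^2 .$$

(c) If the class is restricted to $a\equiv\bar a$ and $|dv/dt|\le1$, the left side in (b) is still strictly greater than $2\bar v^2$.

The variance in [1] is therefore a lower bound that no estimator attains uniformly. The gap is substantial: $f_*>1+\gamma\sqrt{\bar a/\bar v}$, and $f_*\approx2.36$ when $\gamma^2\bar a=\bar v$. The bias found in [1] can be removed in each fixed model, but the cubic term in (3) represents a cost that every estimator pays in the worst case.

### 2.3 Ideas used

The lower bounds use feedback to hide the volatility from the observer. The device is *posterior matching*, from the theory of communication with feedback [14, 15]. For Theorems 1 and 2 we combine it with Gyöngy's mimicking theorem [16], applied to Gaussian mixtures as in [17]. The filter in Section 6 is in the spirit of Nelson and Foster [18]. Grid-adapted models with identical sampled laws also occur in [10], where they are built from jumps.

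In the proofs, $O_q(x)$ denotes a variable whose $L^q$ norm is at most $Cx$, uniformly over the class. Other notation is local to each section. We use the Burkholder–Davis–Gundy inequalities without comment.

## 3. The upper bound in Theorem 1

Put $\vartheta=(Ln^{-H})^{1/(2H+1)}\le1$ and $k=\lfloor\min(\sqrt n,\vartheta^{-2})\rfloor$. Let $Y_i=n\,\Delta_iX\Delta_iX^\top$ and $\bar c_i=n\int_{I_i}c_t\,dt$. Then
$$Y_i=\bar c_i+\epsilon_i+O_2(n^{-1/2}),$$
where the $\epsilon_i=O_2(1)$ are martingale differences.

For $i>k$, let $\hat c_i$ be the Euclidean projection onto $\mathcal K$ of the average of $Y_{i-k},\dots,Y_{i-1}$. For $t\in I_i$,
$$\|\hat c_i-c_t\|_2^2\le C\big(k^{-1}+L^2(k/n)^{2H}\big)\le C(n^{-1/2}+\vartheta^2).$$
Take the usual one-step estimator $T=n^{-1}\sum_{i>k}\{g(\hat c_i)+Dg(\hat c_i)[Y_i-\hat c_i]\}$. Its error is
$$\frac1n\sum_{i>k}Dg(\hat c_i)[Y_i-\bar c_i]-\sum_{i>k}\int_{I_i}\big\{g(c_t)-g(\hat c_i)-Dg(\hat c_i)[c_t-\hat c_i]\big\}dt+O(k/n).$$
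The first sum is $O_2(n^{-1/2})$, because $\hat c_i$ is $\mathcal F_{t_{i-1}}$-measurable. The second is $O_1(n^{-1/2}+\vartheta^2)$ by Taylor's formula. ∎

## 4. The lower bounds in Theorems 1 and 2

Since $g$ is not affine, we can choose a matrix $c_*$, a symmetric matrix $A$ and $\kappa>0$ with the following properties, after replacing $g$ by $-g$ if necessary. For $|y|\le1$, the matrix $c_*+yA$ lies in $\mathcal K$, and $G(y)=g(c_*+yA)$ satisfies $G''(y)\ge2\kappa$.

### 4.1 Two martingales with the same sampled law

We work on $[0,N]$, with observations at the integers. Let $\delta>0$ be small and let $N\ge8\delta^{-2}$. Set $\delta_0=0$ and
$$\delta_i=\min\{\delta,\ \delta^3(i-1),\ \delta^3(N-i)\},\qquad 1\le i\le N.$$
At least $N/2$ of the $\delta_i$ equal $\delta$.

**Proposition 4.** There are two continuous martingales on $[0,N]$, called *hidden* and *flat*, with spot covariances of the form $c_*+w_tA$ and the following properties.

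1. Their unit increments have the same joint law. These increments are independent, centred, and have covariance $c_*$.
2. In both, $w$ is continuous and adapted, $w_0=w_N=0$, $|w|\le C\delta$, and $\|w_t-w_s\|_p\le C\delta^2|t-s|^{1/2}$.
3. In the hidden model, $\int_{i-1}^iw_t\,dt=\delta_iU_i$, where each $U_i$ is uniform on $[-1,1]$.
4. In the flat model, $\|w_t\|_p\le C\delta^2$.

*Proof.* Let $\varphi_y$ be the $N(0,c_*+yA)$ density. For $0\le\beta\le1$ put
$$\bar\varphi_\beta(z)=\tfrac12\int_{-1}^1\varphi_{\beta u}(z)\,du,\qquad \pi_\beta(u\mid z)=\frac{\varphi_{\beta u}(z)}{2\bar\varphi_\beta(z)} .$$
Thus $\pi_\beta$ is the posterior density of a uniform variable $U$, given $z\sim\varphi_{\beta U}$.

For $|f|\le1$, let $m_f(\beta,z)=\int f(u)\pi_\beta(u\mid z)\,du$. A derivative of $m_f$ is the posterior covariance of $f$ with the corresponding derivative of $\log\varphi_{\beta u}(z)$. Hence
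$$m_f(0,z)=\tfrac12\int_{-1}^1f,\qquad|\partial_\beta m_f|\le C(1+|z|^2),\qquad|\nabla_zm_f|\le C\beta|z| . \tag{4}$$

*The hidden model.* Let $U_1$ be uniform on $[-1,1]$ and $\mathcal F_0$-measurable. Put $\psi(x)=(1-x)(1-3x)$, so that $\psi(0)=1$, $\psi(1)=0$ and $\int_0^1\psi=0$. Given $U_i$, define
$$w_{i-1+x}=\delta_iU_i+(w_{i-1}-\delta_iU_i)\psi(x),\qquad0\le x\le1 .$$
This path is known at time $i-1$. Its mean and its final value both equal $\delta_iU_i$. So, given $\mathcal F_{i-1}$, the $i$th increment $z_i$ has density $\varphi_{\delta_iU_i}$. Update by
$$U_{i+1}=2\int_{-1}^{U_i}\pi_{\delta_i}(u\mid z_i)\,du-1 .$$

Suppose $U_i$ is uniform and independent of $z_1,\dots,z_{i-1}$. Then $(U_i,z_i)$ is independent of these variables, and $z_i\sim\bar\varphi_{\delta_i}$. By the probability integral transform, $U_{i+1}$ is uniform given $z_1,\dots,z_i$. By induction, the $z_i$ are independent with densities $\bar\varphi_{\delta_i}$, and property 3 holds.

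Write $U_{i+1}-U_i=D_i(U_i,z_i)$. By (4), $|D_i(u,z)|\le C\delta(1+|z|^2)$. The posterior averages to the prior, so $\int D_i(u,z)\bar\varphi_{\delta_i}(z)\,dz=0$ for each $u$. Therefore
$$\big|\mathbb E[U_{i+1}-U_i\mid\mathcal F_{i-1}]\big|\le C\delta\int(1+|z|^2)\,|\varphi_{\delta_iU_i}-\bar\varphi_{\delta_i}|\,dz\le C\delta^2 .$$
It follows that
$$\|U_{i+l}-U_i\|_p\le\min\{2,\ C(\delta\sqrt l+\delta^2l)\}\le C'\delta\sqrt l .$$
Also $|\delta_{i+l}-\delta_i|\le\min(\delta,\delta^3l)\le\delta^2\sqrt l$. This gives property 2 at integer times. It extends to all times because $\psi$ is Lipschitz.

*The flat model.* We construct each unit interval independently. Fix a smooth nondecreasing function $\chi$ equal to $0$ on $[0,1/3]$ and to $1$ on $[2/3,1]$.

For the $i$th interval, first take an auxiliary martingale $(Y_x)_{x\le1}$, starting at $0$, with spot covariance $c_*+\delta_i\chi'(x)UA$. Here $U$ is uniform and independent of the driving Brownian motion. Then $Y_1\sim\bar\varphi_{\delta_i}$. The conditional mean of the spot covariance given $Y_x=z$ is $c_*+q(x,z)A$, where
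$$q(x,z)=\delta_i\chi'(x)\,m_{\rm id}\big(\delta_i\chi(x)/x,\ z/\sqrt x\big).$$
The function $q$ is smooth and vanishes for $x\notin[1/3,2/3]$. By (4),
$$|q|\le C\delta,\qquad|q|+|\partial_xq|+|\nabla_zq|\le C\delta^2(1+|z|^2). \tag{5}$$
Thus the equation
$$dY'_x=(c_*+q(x,Y'_x)A)^{1/2}dW_x,\qquad Y'_0=0,$$
has a strong solution and is unique in law.

Gyöngy's theorem [16, Theorem 4.6] applies to an Itô martingale $Y$ with bounded, uniformly positive definite spot covariance $\Sigma_x$. It states that the equation with diffusion matrix $\mathbb E[\Sigma_x\mid Y_x=z]$ has a weak solution with the same one-dimensional marginals as $Y$. Hence $Y'_1\sim\bar\varphi_{\delta_i}$.

Use $Y'$ as the increment process on $[i-1,i]$, so that $w_{i-1+x}=q(x,Y'_x)$. Property 1 follows. Properties 2 and 4 follow from (5), the moment bounds for the increments of $Y'$, and the vanishing of $w$ at the integers. ∎

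### 4.2 The functional separates the two models

Let $\Gamma=N^{-1}\int_0^N(G(w_t)-G(0))\,dt$.

**Lemma 5.** Let $0<\eta\le1$ and $D=\kappa\eta^2\delta^2/16$. Every function $T$ of the unit increments satisfies
$$\mathbb P_{\rm hid}(|T-\Gamma|\ge D)+\mathbb P_{\rm flat}(|T-\Gamma|\ge D)\ \ge\ 1-2\eta-C\,\frac{N^{-1/2}+\delta^4}{\eta^2\delta^2}. \tag{6}$$

*Proof.* Let $\bar w=N^{-1}\int_0^N w_t\,dt$. In both models $N^{-1}\sum z_iz_i^\top=c_*+\bar wA+O_2(N^{-1/2})$, by the martingale property. By property 1, the same average equals $c_*+O_2(N^{-1/2})$. Hence $\bar w=O_2(N^{-1/2})$.

In the flat model, Taylor's formula now gives $\mathbb E|\Gamma|\le C(N^{-1/2}+\delta^4)$. Therefore
$$\mathbb P_{\rm flat}(\Gamma>D)\le C(N^{-1/2}+\delta^4)/D.$$

In the hidden model, Jensen's inequality gives
$$\Gamma\ge G'(0)\bar w+\kappa N^{-1}\sum_i\delta_i^2U_i^2 .$$
By Markov's inequality, with probability at least $1-2\eta$, more than half of the indices with $\delta_i=\delta$ have $|U_i|>\eta$. On this event the last term is at least $4D$. Therefore
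$$\mathbb P_{\rm hid}(\Gamma<3D)\le2\eta+CN^{-1/2}/D.$$

Finally, $T$ has the same law in both models, so $\mathbb P_{\rm hid}(T\le2D)+\mathbb P_{\rm flat}(T>2D)=1$. These three facts give (6). ∎

### 4.3 Completion of the proof of Theorem 1

Rescale either martingale by $X_t\mapsto n^{-1/2}X_{nt}$. By property 2 and $H\le 1/2$,
$$\|c_t-c_s\|_p\le C\delta\min(1,\delta^2n|t-s|)^{1/2}\le C\delta^{1+2H}n^H|t-s|^H .$$
Take $\delta=\epsilon\vartheta$, where $\epsilon$ is a small constant. Then the Hölder constant is at most $L/2$.

Set $N=n$ and $\eta=1/8$. If $\vartheta^2\ge C_1n^{-1/2}$ for a large constant $C_1$, then $N\ge8\delta^{-2}$ and the right side of (6) is at least $1/2$. The minimax risk is then at least $D/4\asymp\vartheta^2$.

In all cases the risk is also at least a constant times $n^{-1/2}$. To see this, pick $y_0\in(-1,1)$ with $G'(y_0)\ne0$. Apply Le Cam's two-point bound to the constant covariances $c_*+y_0A$ and $c_*+(y_0+\epsilon' n^{-1/2})A$, with $\epsilon'$ small. The two lower bounds prove the theorem. ∎

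### 4.4 Proof of Theorem 2

Let $J_j=[1-2^{1-j},1-2^{-j}]$ for $j\ge1$. For a multiple $n_j$ of $2^j$, put
$$N_j=2^{-j}n_j,\qquad\delta^{(j)}=\epsilon(Ln_j^{-H})^{1/(2H+1)},\qquad\eta_j=1/j,$$
and let $D_j$ be the corresponding value of $D$. Since $H<1/2$ and $\varepsilon_n\to0$, we can choose increasing $n_j$ so large that:

* Proposition 4 applies;
* the last term in (6) is at most $1/j$;
* $2^{-j}D_j>\varepsilon_{n_j}n_j^{-2H/(2H+1)}$.

On each $J_j$, independently, run either the hidden or the flat model, rescaled to the mesh $1/n_j$. The choice is made by a fair coin tossed at time $0$.

The process $w$ vanishes at the endpoints of every $J_j$, and $\sup_{J_j}|w|\to0$. So $c$ is continuous on $[0,1]$, and joining the pieces at most doubles the Hölder constant. The resulting model lies in $\mathcal H(H,L)$.

At sample size $n_j$, condition on all pieces except the $j$th. Then $V(g)$ is a constant plus $2^{-j}\Gamma$, and $T_{n_j}$ is a function of the grid increments in $J_j$. By Lemma 5,
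$$\mathbb P\big(|T_{n_j}-V(g)|\ge2^{-j}D_j\big)\ge\tfrac12(1-3/j).$$
Let $j\to\infty$. ∎

## 5. Proof of Theorem 3(a)

Rescaling $S$ and $\Xi$ reduces Theorem 3 to the case $\bar a=\bar v=1$. This replaces $\gamma^2$ by $\gamma^2\bar a/\bar v$ and changes $\Lambda$ by a constant factor. We assume $\bar a=\bar v=1$ from now on.

### 5.1 The expansion

Put $h=k\Delta$, so that $h^2\le\Delta$ and $h=o(n^{-1/2})$. Let $\epsilon_n$ denote a negative power of $n$, which may change from line to line. Write $s_i=\Delta_iS$ and $z_i=\Delta_iZ$.

Fix a window $j$. Sums run over $j<i\le j+k$, and $a_\circ,v_\circ,\rho_\circ$ denote values at $t_j$. Because $a$ and $v$ are bounded, the increments of $a,v,\sqrt a,\sqrt v$ within the window are $O_q(\epsilon_n)$ for every $q$.

Call a variable *centred* if it is $\mathcal F_{t_{j+k}}$-measurable, is $O_2(\Delta)$, and has mean zero given $\mathcal F_{t_j}$.

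Let $r_i=\int_{I_i}(\rho_t-\rho_\circ)\,dS_t=O_8(\sqrt{h\Delta})$ and $y_i=z_i+r_i$. Then
$$\mathrm{RSS}_j=\sum y_i^2-G,\qquad G=\Big(\sum y_is_i\Big)^2\Big/Q,\qquad Q=\sum s_i^2 .$$
Since $\langle S,Z\rangle=0$, the sum $\sum z_ir_i$ is centred. Hence
$$\sum y_i^2=\sum z_i^2+\text{centred}+O_2(h^2). \tag{7}$$

Next put $w_i=(j+k-i)/k$ and
$$N=\sum s_iz_i=O_8(\sqrt{h\Delta}),\qquad R=\sum w_i\Delta_iM=O_8(\sqrt h).$$
The variable $\sum r_is_i-\int(\rho_t-\rho_\circ)a_t\,dt$, with the integral over the window, is a martingale sum of size $O_6(h\sqrt\Delta)$. Replacing $a_t$ by $a_\circ$ costs $O_6(h^{3/2}\epsilon_n)$. Also $\int(\rho_t-\rho_\circ)\,dt=hR+O_8(h\sqrt\Delta)$. Thus
$$\sum y_is_i=N+a_\circ hR+O_6(\sqrt{h\Delta}\,\epsilon_n).$$
Therefore $G_0=(\sum y_is_i)^2/(a_\circ h)$ is $O_3(\Delta)$, and
$$G_0=\frac{N^2}{a_\circ h}+2NR+O_2(\Delta\epsilon_n+h^2). \tag{8}$$

We now compare $G$ with $G_0$. We have $Q=a_\circ h+O_6(h\epsilon_n)$. Moreover, $Q-\int a_t\,dt=O_q(hk^{-1/2})$ for all $q$. So the event $\{Q<h/(2\Lambda)\}$ has probability smaller than every power of $n$. On that event, use $G\le\sum y_i^2=O_4(h)$. Off it, use $|G-G_0|=G_0|Q-a_\circ h|/Q$. This gives
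$$G-G_0=O_2(\Delta\epsilon_n).$$

The martingale sum $N-\sqrt{a_\circ v_\circ}\sum\Delta_iW^1\Delta_iW^2$ is $O_4(\sqrt{h\Delta}\,\epsilon_n)$. The off-diagonal terms of $NR$ have conditional mean zero. Hence
$$\frac{N^2}{a_\circ h}=v_\circ\Delta+\text{centred}+O_2(\Delta\epsilon_n),\qquad NR=\sum w_is_iz_i\Delta_iM+\text{centred}. \tag{9}$$

Equations (7)–(9) imply $\mathrm{RSS}_j/(k-1)=v_\circ\Delta+O_2(\Delta\epsilon_n)$. Adding this to the expansion of $\mathrm{RSS}_j$ cancels the term $v_\circ\Delta$:
$$\frac k{k-1}\mathrm{RSS}_j=\sum z_i^2-2\sum w_is_iz_i\Delta_iM+\text{centred}+O_2(\Delta\epsilon_n+h^2).$$

Divide by $k$ and sum over $j$.

* Centred terms whose indices $j$ agree modulo $k$ are orthogonal. The centred terms therefore contribute $O_2((nk)^{-1/2})$.
* The remainders contribute $O_2(\epsilon_n/k+h)$.
* The first and last $k$ indices $i$ contribute $O_2(h)$.
* Every other $i$ lies in $k$ windows, over which $2w_i$ averages to $1-1/k$.

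Replacing $1-1/k$ by $1$, and $\Delta_iM$ by $\Delta_i\rho$, costs $O_2(n^{-1/2}/k+\Delta)$. All these errors are $o(n^{-1/2})$, which proves (3).

### 5.2 The risk bound

Define
$$x_i=\sqrt n\Big(z_i^2-\int_{I_i}v_t\,dt\Big),\qquad u_i\Delta=-\sqrt n\,\mathbb E[s_iz_i\Delta_iM\mid\mathcal F_{t_{i-1}}],\qquad E_i=\sum_{l\le i}(x_l+u_l\Delta).$$
By (3) and orthogonality of martingale differences, $\sqrt n(\widehat T_n-\langle Z\rangle_1)=E_n+o_{L^2}(1)$.

The $x_i$ are martingale differences. Itô's formula and $a,v\le1$ give
$$\mathbb Ex_i^2\le2\Delta,\qquad \mathbb E[s_i^2z_i^2\mid\mathcal F_{t_{i-1}}]\le\Delta^2.$$
By Cauchy–Schwarz, $\sum_i\mathbb Eu_i^2\,\Delta\le\mathbb E\langle M\rangle_1\le\gamma^2$.

Let $\lambda=f_*/(f_*-1)$ and $d_i=\lambda-1+i\Delta$. Cauchy–Schwarz also gives
$$(E_{i-1}+u_i\Delta)^2/d_i\le E_{i-1}^2/d_{i-1}+u_i^2\Delta.$$
Since $u_i$ is predictable,
$$\frac{\mathbb EE_i^2}{d_i}\le\frac{\mathbb EE_{i-1}^2}{d_{i-1}}+\mathbb Eu_i^2\,\Delta+\frac{2\Delta}{d_i}.$$
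Summing and using (2), we get $\mathbb EE_n^2\le\lambda(\gamma^2+2\log f_*)=2f_*$. ∎

## 6. Proof of Theorem 3(b) and (c)

The idea is to let $\rho$ move by $\kappa$ times the product of the current shocks to $S$ and $Z$. If $\kappa>0$, the observer can track $\rho$. If $\kappa<0$, there is a tracking error of variance $2|\kappa|$, which looks like extra residual variance. The tracking filter has gain $|\kappa|$ in both cases, so it does not reveal the sign. We choose the sign to reinforce the sampling error accumulated so far.

### Step 1. The controls

Fix $m$. For $j\le m$, let $u_j=u_j(\zeta_1,\dots,\zeta_{j-1})$ be bounded, continuous and odd under $\zeta\mapsto-\zeta$. Put
$$\mathcal E(\zeta)=\sum_{j=1}^m\big(\sqrt{2/m}\,\zeta_j+u_j/m\big).$$
Write $\mathbb E_0$ for expectation when $\zeta$ is standard normal. For each $\epsilon>0$, we can choose $m$ and the $u_j$ so that
$$\frac1m\sum_j\mathbb E_0u_j^2<\gamma^2,\qquad\mathbb E_0\mathcal E^2>2f_*-\epsilon . \tag{10}$$

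Indeed, take $1<f<f_*$, $\lambda=f/(f-1)$ and $d_j=\lambda-1+j/m$. First let
$$u_j=\sqrt{2/m}\sum_{l<j}\zeta_l/d_l .$$
Then $\mathcal E=\lambda\sqrt{2/m}\sum_{l\le m}\zeta_l/d_l$. As $m\to\infty$, the two quantities in (10) converge to $2(f-1-\log f)<\gamma^2$ and to $2f$. Take $f$ close to $f_*$ and $m$ large, and then truncate the $u_j$ symmetrically at a high level.

### Step 2. The model

Split the sampling intervals into $m$ consecutive blocks of $\ell=\lfloor n/m\rfloor$ intervals. Let $\theta_1,\dots,\theta_m$ be uniform on $[-\tau,\tau]$, and let $U_1\sim N(0,1)$. These variables are independent and $\mathcal F_0$-measurable.

The variable $\zeta_j$ is defined below at the end of block $j$. So $u_j$ is known at the start of block $j$. If $i$ is the $l$th index of block $j$, put
$$\omega_i=\min\{1,\ n^{-3/4}(l-1),\ n^{-3/4}(\ell-l)\},\qquad\kappa_i=-\frac{u_j\omega_i^2}{\sqrt n},\qquad P_i=|\kappa_i|-\kappa_i .$$
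For $i>m\ell$, take $\theta_j$, $u_j$ and $\omega_i$ to be zero. Note that
$$P_i+\kappa_i-|\kappa_i|=0,\qquad(P_i/2-|\kappa_i|)\sqrt{P_i}=0,\qquad\big|\sqrt{P_{i+1}}-\sqrt{P_i}\big|\le C/n . \tag{11}$$

On $I_i$, write $t=t_{i-1}+x/n$ and introduce the local Brownian motions
$$A_x=\sqrt n\,(W^1_t-W^1_{t_{i-1}}),\qquad B_x=\sqrt n\,(W^2_t-W^2_{t_{i-1}}).$$
Start from $\hat\rho_1=r_1=0$. Set $a\equiv1$ and
$$\rho_t=\hat\rho_i+\sqrt{P_i}\,U_i+(1-x)r_i+\kappa_iA_xB_x,$$
$$v_t=1+n^{-1/4}\tanh\big(n^{1/4}F_i(x)\big),$$
$$F_i(x)=6x(1-x)\big(\theta_j/\sqrt n-P_i\big)-(12P_i+8\kappa_i)(1-x)(A_x^2-x).$$

In this section the increments are normalized. Put
$$s_i=\sqrt n\,\Delta_iS=A_1,\qquad e_i=\sqrt n\,\Delta_i\Xi-\hat\rho_is_i .$$
Let $N_x=(A_x^2-x)/2$. Integration by parts gives
$$e_i=\sqrt{P_i}\,U_is_i+r_iJ_i+\xi_i,$$
where
$$J_i=\int_0^1(1-x)\,dA_x,\qquad\xi_i=\int_0^1\big(\sqrt v+\kappa_i(N_1-N_x)\big)\,dB_x .$$
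The last integral is a Wiener integral given $\mathcal F_{t_{i-1}}$ and $A$. Conditionally, $\xi_i\sim N(0,\sigma_i^2)$, where
$$\sigma_i^2=\int_0^1\big(\sqrt v+\kappa_i(N_1-N_x)\big)^2dx .$$

Put $\nu_i^2=\sigma_i^2+P_is_i^2$. The recursion is completed by
$$\hat\rho_{i+1}=\hat\rho_i+|\kappa_i|s_ie_i, \tag{12}$$
$$U_{i+1}=\frac{\nu_i^2U_i-\sqrt{P_i}\,s_ie_i}{\sigma_i\nu_i}=\frac{\sigma_i}{\nu_i}U_i-\frac{\sqrt{P_i}\,s_i}{\nu_i}\cdot\frac{\xi_i+r_iJ_i}{\sigma_i}, \tag{13}$$
$$r_{i+1}=\rho_{t_i}-\hat\rho_{i+1}-\sqrt{P_{i+1}}\,U_{i+1}.$$
The definition of $r_{i+1}$ makes $\rho$ continuous. Finally, at the end of block $j$, put
$$\hat\theta_j=\sqrt n\,\log\Big(\ell^{-1}\sum_{i\in\text{block }j}e_i^2\Big),\qquad\zeta_j=\frac{\hat\theta_j-\theta_j}{\sqrt{2m}} .$$

### Step 3. Moment estimates

Write $O_*(y)$ for a variable whose conditional $L^q$ norm given $\mathcal F_{t_{i-1}}$ is at most $C_qy$, for every $q$. The constants are deterministic. They may depend on $m$, $\tau$ and $\sup|u_j|$.

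Directly from the definitions, $\sigma_i^2-1$, $\nu_i^2-1$ and $\xi_i-B_1$ are $O_*(n^{-1/2})$.

Also $\sigma_i^{-1}=O_*(1)$. To see this, let $\Gamma$ be the $1/4$-Hölder norm of $N$, which has all moments. For large $n$, the integrand defining $\sigma_i^2$ is at least $1/16$ whenever $1-x\le(1+4\Gamma)^{-4}$.

We have
$$\nu_i^2=\int_0^1v\,dx+2\kappa_i\int_0^1(N_1-N_x)\,dx+P_is_i^2+O_*(1/n).$$
Since $\mathbb E[A_x^2-x\mid A_1]=x^2(A_1^2-1)$, it follows that
$$\mathbb E[\nu_i^2\mid\mathcal F_{t_{i-1}},s_i]=\mathbb E\Big[\int_0^1v\,dx\,\Big|\,\mathcal F_{t_{i-1}},s_i\Big]+P_i+\big(P_i+\tfrac23\kappa_i\big)(s_i^2-1)+O_*(1/n). \tag{14}$$
Now $v=1+F_i+O_*(1/n)$ and $\int_0^1(1-x)x^2dx=1/12$. So our choice of $F_i$ gives
$$\mathbb E[\nu_i^2\mid\mathcal F_{t_{i-1}},s_i]=\exp(\theta_j/\sqrt n)+O_*(1/n). \tag{15}$$

We next prove that
$$\max_i\|r_i\|_8\le C/n . \tag{16}$$
By definition,
$$r_{i+1}=\sqrt{P_i}(U_i-U_{i+1})+\kappa_is_iB_1-|\kappa_i|s_ie_i+\big(\sqrt{P_i}-\sqrt{P_{i+1}}\big)U_{i+1}.$$
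We have $\sigma_i/\nu_i=1-P_is_i^2/2+O_*(1/n)$. Thus, up to errors $O_*(1/n)(1+|U_i|)+O_*(n^{-1/2})|r_i|$,
$$\sqrt{P_i}(U_i-U_{i+1})\approx\tfrac12P_i^{3/2}s_i^2U_i+P_is_iB_1,\qquad|\kappa_i|s_ie_i\approx|\kappa_i|\sqrt{P_i}\,s_i^2U_i+|\kappa_i|s_iB_1 .$$
The main terms cancel by (11). Hence
$$\|r_{i+1}\|_8\le Cn^{-1}\big(1+\|U_i\|_8+\|U_{i+1}\|_8\big)+Cn^{-1/2}\|r_i\|_8 . \tag{17}$$

To bound $U_i$, condition on $W^1$ and on the past at the start of a block. Within that block, the coefficients $\sigma_i/\nu_i$ and $\sqrt{P_i}s_i/\nu_i$ are then deterministic, and their squares sum to one. The variables $\xi_i/\sigma_i$ are independent standard normals.

Iterating (13) therefore writes $U_{i+1}$ as the sum of three terms: a contraction of its value at the start of the block, a conditionally centred Gaussian of variance at most one, and the accumulated terms in $r$. There are only $m$ blocks, so
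$$\|U_{i+1}\|_8\le C+Cn^{-1/4}\sum_{l\le i}\|r_l\|_8 .$$
Let $R_i=n\max_{l\le i}\|r_l\|_8$. Then (17) gives $R_{i+1}\le\max(R_i,\ C+Cn^{-1/4}R_i)$. For large $n$, induction proves (16).

### Step 4. The law of the data

Let $d_H^2(p,q)=\int(\sqrt p-\sqrt q)^2$ be the squared Hellinger distance. We make three comparisons.

*First comparison: removing $r_i$.* Consider the sequence consisting of $\theta$, $U_1$ and the pairs $(A^{(i)},e_i)$, where $A^{(i)}$ is the path $A$ on $I_i$. By the first form of (13), $U_i$ is a function of the terms preceding the $i$th pair. So are $\kappa_i$ and $P_i$.

Let $\mathbb P'$ be the law of this sequence when, given the preceding terms and $A^{(i)}$, the variable $e_i$ is drawn from $N(\sqrt{P_i}U_is_i,\sigma_i^2)$. The chain rule and convexity of relative entropy, together with (16), give
$$\mathrm{KL}(\mathbb P\,\|\,\mathbb P')\le\sum_i\mathbb E\frac{r_i^2J_i^2}{2\sigma_i^2}=O(1/n).$$

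Let $\mathcal G_i=\sigma(\theta,(A^{(l)},e_l)_{l\le i})$. Under $\mathbb P'$, suppose that $U_i$ is standard normal and independent of $\mathcal G_{i-1}$. Given $\mathcal G_{i-1}$ and $A^{(i)}$, the pair $(e_i/\nu_i,U_{i+1})$ is then an orthogonal transform of a standard normal pair. So $U_{i+1}$ is standard normal and independent of $\mathcal G_i$. By induction,
$$e_i\mid\mathcal G_{i-1},A^{(i)}\ \sim\ N(0,\nu_i^2)\qquad\text{under }\mathbb P'. \tag{18}$$

By (15) and (18), $e_i^2$ has $\mathcal G_{i-1}$-conditional mean $1+\theta_j/\sqrt n+O(1/n)$. Its conditional variance is $2+o(1)$, and its higher moments are bounded. The martingale central limit theorem gives
$$\zeta\Rightarrow N(0,I_m)\quad\text{under }\mathbb P',\text{ and hence under }\mathbb P. \tag{19}$$

*Second comparison: removing the mixture.* Let $\mathcal D=(s_i,e_i)_{i\le n}$ and $w_j=\exp(\theta_j/\sqrt n)$. Let $\mathbb Q$ be the law of $(\theta,\mathcal D)$ with the same law for $\theta$, under which the $s_i\sim N(0,1)$ and $e_i\sim N(0,w_j)$ are all independent given $\theta$.

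Under $\mathbb P'$, the conditional law of $(s_i,e_i)$ given $\mathcal G_{i-1}$ depends only on $\theta$ and the earlier $e_l$. In (18), replace $\nu_i^2$ by $w_j$ whenever it lies outside $[1/2,3/2]$. This event has conditional probability smaller than every power of $n$.

Let $\phi_w$ be the $N(0,w)$ density. For $w_j\in[0.9,1.1]$, the map $w\mapsto\phi_w/\phi_{w_j}\in L^2(\phi_{w_j})$ has uniformly bounded first and second derivatives on $[1/2,3/2]$. Expand it to first order and average over $\nu_i^2$ given $s_i$. The squared Hellinger distance between the two conditional laws of $(s_i,e_i)$ is then at most
$$C_0\,\mathbb E\big(\mathbb E[\nu_i^2-w_j\mid s_i]\big)^2+O(n^{-2}). \tag{20}$$
Here the past is held fixed, and $C_0$ is an absolute constant.

By (15), the bound (20) is $O(n^{-2})$, uniformly in the past. Uniform bounds on conditional squared Hellinger distances add. Combining this with the first comparison, we obtain $d_H(\mathbb P,\mathbb Q)\to0$ for the laws of $(\theta,\mathcal D)$.

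*Third comparison: decoupling $\zeta$.* The vector $\mathcal D$ is equivalent to $(\hat\theta,\mathcal D^\circ)$. Here $\mathcal D^\circ$ lists the $s_i$, the direction of the vector of $e_i$ in each block, and the leftover $e_i$.

Under $\mathbb Q$, the variables $\theta$, $\zeta$ and $\mathcal D^\circ$ are independent, and $\hat\theta=\theta+\sqrt{2m}\,\zeta$. The $\zeta_j$ are independent copies of $\sqrt{n/(2m)}\log(\chi^2_\ell/\ell)$. By Scheffé's lemma they converge to $N(0,1)$ in total variation.

Shifting the uniform law on $[-\tau,\tau]^m$ by a vector $y$ changes it by at most $|y|_1/(2\tau)$ in total variation. So there is a law $\mathbb Q^\circ$ for $(\mathcal D,\zeta)$ under which $\zeta$ is standard normal and independent of $\mathcal D$, and
$$d_H^2(\mathbb Q,\mathbb Q^\circ)\le C_m/\tau+o(1). \tag{21}$$
The constant $C_m$ depends only on $m$.

### Step 5. The model belongs to the class

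On $I_i$, the drift of $\rho$ is $b=-nr_i$, and $\eta^2=n\kappa_i^2(A_x^2+B_x^2)$. Both $b$ and $\eta$ are bounded in $L^8$, the former by (16). By (19) and (10), for large $n$,
$$\mathbb E\langle\rho\rangle_1=\sum_i\mathbb E\kappa_i^2\le\frac1m\sum_j\mathbb Eu_j^2<\gamma^2 .$$

The process $v$ equals $1$ at the grid points. Within each interval, $\|v_t-v_s\|_2\le C|t-s|^{1/2}$. So this bound holds on all of $[0,1]$, with a larger constant.

Finally, $|v-1|\le n^{-1/4}$. Multiplying $\Xi$ by $(1+n^{-1/4})^{-1/2}$ therefore gives a model in $\mathcal A(\Lambda)$, with $\Lambda$ independent of $n$. This changes risks by a factor $1+o(1)$, which we ignore.

### Step 6. The lower bound

We have $\langle Z\rangle_1=1+n^{-1}\sum_i\int_0^1F_i\,dx+O_2(1/n)$. The terms involving $A_x^2-x$ are martingale differences and contribute $O_2(1/n)$. Hence
$$\sqrt n(\langle Z\rangle_1-1)=\frac1m\sum_j(\theta_j-|u_j|-u_j)+o_{\mathbb P}(1)=\frac1m\sum_j(\hat\theta_j-|u_j|)-\mathcal E(\zeta)+o_{\mathbb P}(1). \tag{22}$$

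By (12), the observations are a function of $\mathcal D$ and $(|u_j|)_j$. Each $|u_j|$ is even in $\zeta$. So for every estimator $T$,
$$\sqrt n\,(T-\langle Z\rangle_1)=\Phi(\mathcal D,\zeta)+\mathcal E(\zeta)+o_{\mathbb P}(1).$$
Here $\Phi$ is even in $\zeta$, $\mathcal E$ is odd, and the remainder does not depend on $T$.

Let $p$ be the density of $(\mathcal D,\zeta)$ under $\mathbb P$, with respect to a measure invariant under $\zeta\mapsto-\zeta$. Let $p^-$ be its reflection. For $K>0$ we have, pointwise,
$$\tfrac12p\,\big[(\Phi+\mathcal E)^2\wedge K\big]+\tfrac12p^-\big[(\Phi-\mathcal E)^2\wedge K\big]\ge\frac{2pp^-}{p+p^-}\Big(\mathcal E^2\wedge\frac K4\Big).$$
If neither truncation is active, this follows by minimizing over $\Phi$. Otherwise the left side is at least $\frac K2\min(p,p^-)$, which suffices. We also have
$$\frac{2pp^-}{p+p^-}\ge\frac{p+p^-}2-\big(\sqrt p-\sqrt{p^-}\big)^2 .$$

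The law $\mathbb Q^\circ$ is invariant under the reflection, so $d_H(p,p^-)\le2d_H(\mathbb P,\mathbb Q^\circ)$. Integrating the two inequalities and using (19),
$$\liminf_n\ \inf_T\ n\,\mathbb E(T-\langle Z\rangle_1)^2\ \ge\ \mathbb E_0\Big(\mathcal E^2\wedge\frac K4\Big)-K\limsup_nd_H^2(\mathbb P,\mathbb Q^\circ). \tag{23}$$

By Step 4, the last term is at most $KC_m/\tau$. Choose first $K$ and then $\tau$ large, and take $\Lambda$ from Step 5. By (10), the right side of (23) exceeds $2f_*-2\epsilon$. Together with (a), this proves (b). ∎

### Step 7. Proof of (c)

Take $m=2$, $u_1=0$ and $u_2=\epsilon\tanh\zeta_1$, with $0<\epsilon<\gamma$. In Step 2, replace $v$ by the piecewise linear process with $v_0=1$ and
$$v_{t_i}=1+\omega_i^2\theta_j/\sqrt n-P_i .$$
This process is adapted, and $|dv/dt|=O(n^{-1/4})$.

The one substantive change is in (15). By (14), its right side acquires the term $(P_i+\frac23\kappa_i)(s_i^2-1)$. This term has mean zero, and its coefficient is at most $2\epsilon/\sqrt n$ in absolute value. There is also an error $O(n^{-1/2})$ at the $O(n^{3/4})$ indices near the ends of the blocks.

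Consequently (16), (18), (19) and (21)–(23) still hold, as does membership of the class. Summing (20) now gives $d_H^2(\mathbb P,\mathbb Q)\le8C_0\epsilon^2+o(1)$.

Take $\tau=\epsilon^{-2}$ and $K=\epsilon^{-1/2}$. Since $\mathcal E=\zeta_1+\zeta_2+\frac\epsilon2\tanh\zeta_1$, the right side of (23) is at least
$$2+\epsilon\,\mathbb E_0[\zeta_1\tanh\zeta_1]-O(\epsilon^{3/2}).$$
This exceeds $2$ for small $\epsilon$. ∎

## 7. Remarks

**The factor $f_*$ is entirely due to feedback.** Suppose that $\langle\rho,S\rangle=\langle\rho,Z\rangle=0$. Then $u_i=0$ in Section 5.2, because $\Delta_iS\,\Delta_iZ$ is a sum of stochastic integrals against $S$ and $Z$. Section 6 with $u_j\equiv0$ gives the matching lower bound. So on this subclass the minimax constant is exactly the classical value $2\bar v^2$.

**Scope.** The upper bounds assume equidistant sampling without jumps or noise. Theorem 3 assumes in addition that $S$ and $\Xi$ are martingales. It bounds the coefficients of $\rho$ in moments, and we make no claim about the constant under almost sure bounds.

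The least favourable models in Theorem 3 depend on $n$, so that theorem is consistent with the fixed-model limit theorems of [1, 3]. Theorems 1 and 2 leave room for faster rates in particular rough volatility models. They show that such rates must use the structure of the model, since path regularity alone cannot provide them.
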